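# INVERSE SPECTRAL PROBLEM WITH ONE SET OF EIGENVALUES FOR THE MULTIDIMENSIONAL SCHRÖDINGER EQUATION

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study $-\Delta+V$ on a bounded domain $\Omega\subset\mathbf R^d$, $d\ge2$, with the boundary condition $\partial_\nu u+(\Gamma+\beta)u=0$, where $\Gamma$ is a known function on $\mathbf R^d$. We prove that, for a generic $\Gamma$ of class $C^r$, the eigenvalues of this one problem determine $\Omega$, $V$, and $\beta$ among all sufficiently smooth ones, even if finitely many eigenvalues are missing. No symmetry, analyticity, convexity, smallness, or genericity is required of the unknowns. This gives a counterpart of the Borg–Marchenko theorem in every dimension $d\ge 2$, in which one suitably chosen boundary condition is enough.

## 1. INTRODUCTION

A basic question of inverse spectral theory is whether a differential operator can be recovered from eigenvalues alone. Borg [1] showed that on an interval one spectrum is in general insufficient, but that the spectra for two boundary conditions determine the potential. Borg [2] and Marchenko [3] obtained the same conclusion on the half line when the spectrum is discrete. Aktosun and Weder [4] allowed a continuous spectrum, and replaced the norming constants of the bound states by eigenvalues for a second boundary condition. They stressed the physical reason for seeking such theorems: energy levels have a direct physical meaning, and norming constants do not.

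In several dimensions, the standard uniqueness theorems still use norming data. Nachman, Sylvester, and Uhlmann [5] and Novikov [6] recover the potential from the eigenvalues together with boundary traces of the eigenfunctions. Isozaki [7] showed that finitely many of these data can be omitted. The result closest to ours is due to Kurylev, Lassas, and Weder [8]. They use eigenvalues only, but need the spectra for an infinite-dimensional family of Robin conditions, from which the boundary traces are found by differentiation.

Other results based on eigenvalues alone require special structure. Guillemin and Kazhdan [9] determine a potential on a closed negatively curved surface with simple length spectrum. Guillemin and Melrose [10] determine a symmetric Robin coefficient on an ellipse, and radial potentials are treated in [11]. Kac's problem [12] of determining the domain has counterexamples [13]. It has positive answers for certain symmetric analytic domains [14] and for ellipses of small eccentricity [15].

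Consider the problem

$$-\Delta u+Vu=\lambda u\ \text{ in }\Omega,\qquad \partial_\nu u+(\Gamma+\beta)u=0\ \text{ on }\partial\Omega,\tag{1.1}$$

where $\Omega\subset\mathbf R^d$ is bounded, $d\ge2$, and $\nu$ is the outward normal. The impedance $\Gamma$ is chosen by the observer. The potential $V$ and the coefficient $\beta$ are unknown. Can finitely many impedances be fixed in advance so that their spectra determine every $V$? Can $\beta$ and $\Omega$ be determined as well?

We show that a single impedance does all of this, and that a generic impedance has this property. The order of the quantifiers is the main point: $\Gamma$ is chosen first, and it then distinguishes all pairs of unknowns. To our knowledge, no finite set of boundary conditions was previously known to determine all smooth potentials on a general domain.

The unknowns must be smoother than $\Gamma$, and some assumption of this kind is necessary (Example 6.2). We obtain nothing for a prescribed condition such as the Dirichlet or Neumann one, nor for potentials that are merely bounded.

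The method is as follows. We perturb $\Gamma$ by $n$ small bumps with random heights near each end of a chord of $\Omega$. The part of a spectral trace that is bilinear in the two groups of heights is governed by the wave traveling along the chord, and this wave records the integral of $V$. A decoupling inequality removes all other contributions, so no information on the billiard flow is needed. A given pair of unknowns then remains indistinguishable with probability at most $2(C/n)^{n/8}$. This beats the metric entropy of a class of smooth unknowns.

Several ingredients come from elsewhere. Reading integrals along rays from spectral traces goes back to [9,10]. Comparing a small probability with a covering number is the method of the embedding theorems in [16,17]. The decoupling inequality is used for random quadratic forms in [18]. The idea of packing infinitely many experiments into one appears, for the wave equation, in [19].

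Section 2 states the theorems. Section 3 contains the estimates for the direct problem, and Section 4 the proofs of the theorems. Section 5 concerns recovery from finitely many eigenvalues, and Section 6 gives examples.

## 2. MAIN THEOREMS

A *triple of class $C^m$* is a triple $\mathcal E=(\Omega,V,\beta)$ of the following kind. The set $\Omega\subset\mathbf R^d$ is nonempty, bounded, and open, and it lies on one side of its $C^m$ boundary. The functions $V\in C^m(\overline\Omega)$ and $\beta\in C^m(\partial\Omega)$ are real.

For a real continuous $\Gamma$, put $\eta:=\Gamma+\beta$. Problem (1.1) defines the selfadjoint operator $H$ with the form

$$\int_\Omega\left(|\nabla u|^2+V|u|^2\right)dx+\int_{\partial\Omega}\eta\,|u|^2\,dS,\qquad u\in H^1(\Omega).\tag{2.1}$$

Its eigenvalues, repeated according to multiplicity, are $\lambda_1(\mathcal E,\Gamma)\le\lambda_2(\mathcal E,\Gamma)\le\cdots$. Our data set is

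$$\mathcal D:=\{\lambda_i(\mathcal E,\Gamma)\}_{i>i_1},\tag{2.2}$$

where the number $i_1$ of missing eigenvalues need not be known. A tilde marks the quantities belonging to a second triple.

Let $C_b^r$ be the Banach space of real functions on $\mathbf R^d$ with bounded continuous derivatives up to order $r$. A Borel subset of a Banach space is *shy* if some compactly supported probability measure vanishes on all its translates. The complement of a shy set is *prevalent*. This is the usual meaning of "almost every" in infinite dimensions, and a countable union of shy sets is shy [20]. Below, $r_0$ is an integer depending only on $d$, fixed in Proposition 3.6.

**Theorem 2.1** *For $d\ge2$ and each integer $r\ge0$, there are an integer $m=m(d,r)$ and a dense $G_\delta$ set $\mathcal G\subset C_b^r$ with the following property. Suppose that*

(i) *$\Gamma\in\mathcal G$.*

(ii) *$\mathcal E$ and $\tilde{\mathcal E}$ are triples of class $C^m$.*

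(iii) *For some $i_1,i_2\ge0$ we have $\lambda_{i+i_1}(\mathcal E,\Gamma)=\lambda_{i+i_2}(\tilde{\mathcal E},\Gamma)$ for all $i\ge1$.*

*Then $\Omega=\tilde\Omega$, $V=\tilde V$, and $\beta=\tilde\beta$. In other words, $\mathcal D$ uniquely determines $\{\Omega,V,\beta\}$. If $r\ge r_0$, then $\mathcal G$ is also prevalent.*

In the setting of Borg's theorem the domain is known, and the impedance is needed only on its boundary.

**Theorem 2.2** *Let $d,r,m$ be as in Theorem 2.1, and fix a bounded domain $\Omega$ with $C^m$ boundary. For every $\Gamma$ in a dense $G_\delta$ subset of $C^r(\partial\Omega)$, the data $\mathcal D$ uniquely determine $V\in C^m(\overline\Omega)$ and $\beta\in C^m(\partial\Omega)$. If $r\ge r_0$, that subset is also prevalent.*

For smaller classes of unknowns, the impedance can be infinitely differentiable. Call a triple *Gevrey* if $\partial\Omega$, $V$, and $\beta$ belong to some Gevrey class, with $V$ defined near $\overline\Omega$. Real-analytic triples are Gevrey.

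**Theorem 2.3** *Let $d\ge2$. For every $\Gamma$ in a dense $G_\delta$ subset of the Fréchet space $C_b^\infty:=\bigcap_r C^r_b$, the data $\mathcal D$ uniquely determine $\{\Omega,V,\beta\}$ among all Gevrey triples.*

## 3. PRELIMINARIES

For integers $m\ge4$ and $M\ge1$, let $\mathcal K=\mathcal K(m,M)$ consist of the triples $p=(\varphi,V,\beta)$ of real functions on $\mathbf R^d$ such that $\varphi-1$, $V$, and $\beta$ are supported in $|x|\le M$, their $W^{m,\infty}$ norms are at most $M$, and

$$|\varphi|+|\nabla\varphi|\ge1/M,\qquad \min\varphi\le-1/M.$$

Such a $p$ represents a triple with $\Omega=\{\varphi<0\}$. Every triple of class $C^m$ is represented in some $\mathcal K(m,M)$.

We give $\mathcal K$ the $C^1$ metric. It is then compact, and convergence in $\mathcal K$ implies convergence in $C^{m-1}$. Apply the Kolmogorov–Tikhomirov entropy bound [21] to the three functions and their first derivatives. It shows that every subset of $\mathcal K\times\mathcal K$ contains a $\delta$-net whose cardinality is at most

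$$\exp\left(C\delta^{-d/(m-1)}\right).\tag{3.1}$$

In this section, the positive constants $c$ and $C$ may depend on $d,m,M$, and on bounds for $\Gamma$ in the ball $|x|\le M+1$. They are uniform in $p$. We write $\|\cdot\|$ for the norm of $L^2(\Omega)$ and $\tau$ for the boundary trace. The divergence theorem applied to $|u|^2\nabla\varphi$ gives

$$\|\tau u\|^2_{L^2(\partial\Omega)}\le C\|u\|\,\|u\|_{H^1}.\tag{3.2}$$

**Proposition 3.1** *Each $\lambda_i(p,\Gamma)$ is continuous on $\mathcal K\times C_b^0$. If $\Gamma$ is bounded in $C^1$ and the distance $\delta$ between $p,p'\in\mathcal K$ is small, then*

$$|\lambda_i(p,\Gamma)-\lambda_i(p',\Gamma)|\le C\delta\,(1+|\lambda_i(p,\Gamma)|),\qquad i\ge1.\tag{3.3}$$

PROOF: Let $\varphi'$ be the first component of $p'$, and put $\varphi_t=\varphi+t(\varphi'-\varphi)$. The flow of the vector field

$$-(\varphi'-\varphi)\,\frac{\nabla\varphi_t}{|\nabla\varphi_t|^2+\varphi_t^2}$$

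preserves the sign of $\varphi_t$. Its time-one map therefore takes $\Omega$ onto $\Omega'$, and this map is $O(\delta)$-close to the identity in $C^1$.

By (3.2), the form (2.1) plus a large multiple of $\|u\|^2$ is comparable to $\|u\|_{H^1}^2$. After pulling back, the two shifted forms agree up to a factor $1+O(\delta)$, and so do the two $L^2$ norms. The min-max principle gives (3.3). If $\Gamma$ is only continuous and is also varied, the factors still tend to $1$. This proves continuity. ∎

From now on $k$ is a large parameter, $\lambda=z^2$, $\kappa=\operatorname{Im}z$, and $z$ lies in

$$\Pi:=\{z:\ k/3\le\operatorname{Re}z\le2k,\ \ 1\le\operatorname{Im}z\le\sqrt k\}.$$

Define $\|u\|_k^2:=\|\nabla u\|^2+k^2\|u\|^2$ and the bilinear form

$$Q(u,v):=\int_\Omega\left(\nabla u\cdot\nabla v+(V-z^2)uv\right)dx+\int_{\partial\Omega}\eta\,uv\,dS.$$

**Proposition 3.2** *Let $\psi$ be real and Lipschitz with $|\nabla\psi|\le1$. If $u\in H^1(\Omega)$ and $v=e^{(\kappa-1)\psi}u$, then*

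$$\|v\|_k^2\le Ck\,\big|Q\big(u,e^{(\kappa-1)\psi}\overline v\big)\big|,\qquad z\in\Pi.\tag{3.4}$$

PROOF: The value of $Q$ in (3.4) is

$$\|\nabla v\|^2-(\kappa-1)^2\|v\nabla\psi\|^2-z^2\|v\|^2+E_1+2i(\kappa-1)E_2,$$

where $E_1=\int V|v|^2dx+\int\eta|v|^2dS$ and $E_2=\operatorname{Im}\int\overline v\,\nabla\psi\cdot\nabla v\,dx$. Put $E=\|\nabla v\|^2+(\operatorname{Re}z)^2\|v\|^2$. Then $|E_1|\le CE/k$ by (3.2), and $2(\operatorname{Re}z)|E_2|\le E$. Hence, for large $k$,

$$-\operatorname{Im}(\overline zQ)\ge\kappa E-(\kappa-1)E-C\kappa E/k\ge E/2.\qquad∎$$

For a complex $\gamma\in L^\infty(\partial\Omega)$, let $R_\gamma$ be the resolvent at $\lambda=z^2$ of the problem with $\eta$ replaced by $\eta+\gamma$. Put $R:=R_0$ and

$$Z(z;\gamma):=\operatorname{Tr}R_\gamma^{\,d+1}.$$

For real $\gamma$ this equals $\sum_i(\lambda_i-z^2)^{-d-1}$, so it depends only on the spectrum.

**Proposition 3.3** *There is $c_0>0$ such that $Z(z;\gamma)$ is holomorphic and bounded by $C$ for $z\in\Pi$ and $\|\gamma\|_\infty<c_0$. In the situation of (3.3), if $\delta k$ is small, the values of $Z(z;0)$ for $p$ and $p'$ differ by at most $C\delta k$.*

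PROOF: By (3.2), $|\int\gamma|u|^2dS|\le C\|\gamma\|_\infty k^{-1}\|u\|_k^2$. Thus (3.4) with $\psi=0$ persists for the perturbed form when $c_0$ is small. By the Lax–Milgram lemma, $R_\gamma$ exists as a map from the dual of $H^1$ to $H^1$. It is holomorphic, and $\|R_\gamma F\|_k\le C\|F\|$.

The singular values of the embedding $H^1(\Omega)\subset L^2(\Omega)$ are $O(i^{-1/d})$ by Weyl's law. This is uniform on $\mathcal K$ by Proposition 3.1 and compactness. So $R_\gamma$ is bounded in the Schatten class of order $d+1$, which proves the first assertion.

In particular, $\sum_i|\lambda_i-z^2|^{-d-1}\le C$. Since $1+|\lambda_i|\le Ck|\lambda_i-z^2|$ on $\Pi$, the second assertion follows from (3.3). ∎

For the rest of this section, assume that $\Gamma$ is bounded in $C^3$. Let $G(x,y)$ be the kernel of $R$. It is symmetric, and off the diagonal of $\overline\Omega\times\overline\Omega$ it satisfies the homogeneous equation and boundary condition in each variable. If $\tau'$ is the transpose of $\tau$, then $G$ is also the off-diagonal kernel of $\Lambda:=\tau R\tau'$.

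**Proposition 3.4** *Let $z\in\Pi$, $|\psi|\le C$, and $|\nabla\psi|\le1$. Suppose that $u\in H^1(\Omega)$ solves*

$$(-\Delta+V-z^2)u=F,\qquad(\partial_\nu+\eta)u=g,$$

*where $|F|\le e^{-\kappa\psi}$ in $\Omega$ and $|g|+|\nabla g|\le e^{-\kappa\psi}$ on $\partial\Omega$. Then*

$$|u|\le Ck^de^{-\kappa\psi}\quad\text{on }\overline\Omega.\tag{3.5}$$

*Moreover, for $x,y\in\overline\Omega$ with $|x-y|\ge c$,*

$$|G(x,y)|+|\nabla_yG(x,y)|\le Ck^{d+1}e^{-\kappa|x-y|}.\tag{3.6}$$

PROOF: Let $B_x$ be the part of $\overline\Omega$ within distance $1/k$ of $x$. After dilation by $k$, the coefficients and the boundary are uniformly regular. The local $W^{2,q}$ estimates [22] and Sobolev embedding give

$$|u(x)|+k^{-1}|\nabla u(x)|\le C\Big(k^{d/2}\|u\|_{L^2(B_x)}+\sup_{B_x}|F|+\sup_{B_x\cap\partial\Omega}(|g|+|\nabla g|)\Big).\tag{3.7}$$

From (3.2) and (3.4) we get $\|e^{\kappa\psi}u\|\le C$. The weight varies by a bounded factor on $B_x$, so (3.5) follows.

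Next take $F\in L^2$ supported in $B_y$, $g=0$, and $\psi=|\cdot-y|$. Then (3.4) and (3.7) give $|RF(x)|\le Ck^{d/2}e^{-\kappa|x-y|}\|F\|$. This bounds $G(x,\cdot)$ in $L^2(B_y)$, and a second use of (3.7) gives (3.6). ∎

Write $x=(x',x_d)$. Let $\chi$ be a smooth function of $x_d$ that equals $0$ below a horizontal slab and $1$ above it. Take boundary functions $f$ and $g$ supported strictly below and strictly above the slab, respectively. For $u=R\tau'f$ and $v=R\tau'g$,

$$\int_{\partial\Omega}gu\,dS=Q(v,\chi u)-Q(u,\chi v)=\int_\Omega\nabla\chi\cdot(u\nabla v-v\nabla u)\,dw.$$

Thus, for boundary points $x$ below and $y$ above the slab,

$$G(x,y)=\int_\Omega\nabla\chi(w)\cdot\big[G(x,w)\nabla_wG(y,w)-G(y,w)\nabla_wG(x,w)\big]\,dw.\tag{3.8}$$

**Proposition 3.5** *For bounded $f$ and $g$ supported as above, the second derivative of $Z$ with respect to $\gamma$ is*

$$D^2Z(z;0)(f,g)=\frac1{d!}\,\partial_\lambda^{d+1}\iint f(x)\,g(y)\,G(x,y)^2\,dS_x\,dS_y.\tag{3.9}$$

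PROOF: By the Neumann series, the mixed derivative of $R_\gamma$ at $\gamma=0$ is $R\tau'(f\Lambda g+g\Lambda f)\tau R$. By (3.6) and (3.8), $f\Lambda g$ is an integral of uniformly bounded operators of rank at most two. It is therefore of trace class, locally uniformly in $z$, and the same holds for $g\Lambda f$.

Since $\tau R^2\tau'=\partial_\lambda\Lambda$, the trace of the mixed derivative is $2\iint fg\,G\,\partial_\lambda G$. Now use $R_\gamma^{d+1}=\partial_\lambda^dR_\gamma/d!$. ∎

A *chord* of $\Omega$ is a segment $[x,y]$ whose endpoints lie on $\partial\Omega$ and whose interior lies in $\Omega$. We call it *oblique* if it is neither tangent nor normal to $\partial\Omega$ at either end. With $e=(y-x)/|y-x|$, put

$$X(x,y):=\int_{[x,y]}V\,ds+\frac{2\eta(x)}{|e\cdot\nu(x)|}+\frac{2\eta(y)}{|e\cdot\nu(y)|}.\tag{3.10}$$

The next result is a geometrical-optics expansion. We prove it because we need its uniformity.

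**Proposition 3.6** *There is an integer $r_0=r_0(d)\ge3$ with the following property. Let $m>r_0$ and $p_0\in\mathcal K$, and let $[x_0,y_0]$ be an oblique chord of the domain of $p_0$. There are neighborhoods $\mathcal N$ of $p_0$, $U_1$ of $x_0$, and $U_2$ of $y_0$, independent of $\Gamma$, such that*

$$G(x,y)=\frac{4c_d\,z^{(d-3)/2}e^{iz|x-y|}}{|x-y|^{(d-1)/2}}\left[1+\frac{X(x,y)+Y(x,y)}{2iz}+O(k^{-2})\right].\tag{3.11}$$

*Here $c_d=\frac i2(2\pi i)^{(1-d)/2}$, and $Y$ is bounded and independent of $V$ and $\eta$. The estimate is uniform for $p\in\mathcal N$, $x\in\partial\Omega\cap U_1$, $y\in\partial\Omega\cap U_2$, $\Gamma$ bounded in $C^{r_0}$, and $z\in\Pi$ with $\kappa\ge\frac12(\log k)^2$.*

PROOF: Put $J=3d+4$, and let $w_0$ be the midpoint of the chord. We first find $G(x,w)$ for $w$ near $w_0$, and then use (3.8).

*The incident wave.* We use Hadamard's construction [23, Section 17.4]. Let $F_j(q-w)$ be the kernel of $j!\,(-\Delta-z^2)^{-j-1}$ on $\mathbf R^d$. For $j\ge1$ we have $(-\Delta-z^2)F_j=jF_{j-1}$ and $-2\nabla F_j(q)=qF_{j-1}(q)$. Define $\alpha_0=1$ and

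$$\alpha_j(q,w)=-\int_0^1t^{j-1}\big[(-\Delta+V)\alpha_{j-1}\big](w+t(q-w),w)\,dt.$$

Then $u^{\rm in}:=\sum_{j\le J}\alpha_jF_j$ satisfies

$$(-\Delta+V-z^2)u^{\rm in}=\delta_w+F_J\,(-\Delta+V)\alpha_J.$$

The function $F_j(q)$ is a constant multiple of $(z/|q|)^{d/2-1-j}H^{(1)}_{d/2-1-j}(z|q|)$. The standard bounds for Hankel functions show that the last term above is $O(k^{d-J}e^{-\kappa|q-w|})$. Away from $w$, their large-argument expansion gives

$$u^{\rm in}=c_dz^{(d-3)/2}e^{iz|q-w|}\Big[\sum_{j\le J}a_j(q,w)z^{-j}+O(k^{-J-1})\Big],$$

which may be differentiated twice in $q$. Here $a_0=|q-w|^{(1-d)/2}$, and the part of $a_1$ that depends on $V$ is $\frac{a_0}{2i}\int_{[w,q]}V\,ds$.

*The reflected wave.* By transversality, each $q\in\overline\Omega$ near $x_0$ lies on a unique ray from $w$ reflected at a point $q^*\in\partial\Omega$ near $x_0$. The phase $S(q)=|w-q^*|+|q^*-q|$ satisfies $|\nabla S|=1$. On the boundary, $S=|q-w|$ and $\partial_\nu S=-\mu$, where $\mu=\partial_\nu|q-w|>0$.

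With $a_{-1}=b_{-1}=0$, solve along the reflected rays

$$i(2\nabla S\cdot\nabla+\Delta S)\,b_j=(-\Delta+V)b_{j-1},$$

with the initial values

$$i\mu(b_j-a_j)=(\partial_\nu+\eta)(a_{j-1}+b_{j-1})\quad\text{on }\partial\Omega.$$

Put $u^{\rm ref}=c_dz^{(d-3)/2}e^{izS}\sum_{j\le J}b_jz^{-j}$. At a boundary point $x$ we have $a_0+b_0=2a_0$. The part of $a_1+b_1$ that depends on $V$ and $\eta$ is

$$\frac{2a_0}{2i}\Big(\int_{[w,x]}V\,ds+\frac{2\eta(x)}{\mu}\Big).\tag{3.12}$$

*The error.* Let $\zeta$ be a cutoff that equals $1$ near $x_0$ and is supported where $S$ is defined. We apply (3.5) to $G(\cdot,w)-u^{\rm in}-\zeta u^{\rm ref}$ with

$$\psi(q)=|x-w|-|q-x|.$$

The triangle inequality gives $|q-w|\ge\psi(q)$ and $S(q)\ge\psi(q)$. We claim that, for $x$ near $x_0$ and $w$ near $w_0$, the first inequality holds with a margin $\delta>0$ at boundary points outside the interior of $\{\zeta=1\}$, and the second holds with that margin on $\overline\Omega\cap\operatorname{supp}\nabla\zeta$.

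Indeed, take $x=x_0$ and $w=w_0$. The segment $[w_0,x_0]$ meets $\partial\Omega$ only at $x_0$, so in either case equality forces $q=x_0$. Compactness and continuity give the claim.

The errors supported in those two sets thus carry the factor $e^{-\kappa\delta}$, which is smaller than any power of $1/k$. By construction, all remaining errors in the equation and in the boundary condition are $O(k^{d-J}e^{-\kappa\psi})$, in the sense of Proposition 3.4. Therefore

$$G(x,w)=c_dz^{(d-3)/2}e^{iz|x-w|}\sum_{j\le J}(a_j+b_j)z^{-j}+O\big(k^{2d-J}e^{-\kappa|x-w|}\big).\tag{3.13}$$

The same argument applies to $G(y,w)$.

*Joining the two halves.* Choose the $x_d$-axis along $[x_0,y_0]$, and use (3.8) with a thin slab around $w_0$. Insert a cutoff in $w'$ that equals $1$ near the axis and has small support. Where it differs from $1$, we have $|x-w|+|w-y|\ge|x-y|+c$. By (3.6), the part removed is negligible.

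Now substitute (3.13), integrating by parts so that no derivative falls on a remainder. By (3.6), the resulting error is $O(k^{3d+1-J}e^{-\kappa|x-y|})$, which is within the error allowed in (3.11).

What remains is $c_d^2z^{d-2}$ times an integral with phase $|x-w|+|w-y|$ and with an amplitude that is polynomial in $1/z$. For fixed $w_d$, the phase is strictly convex in $w'$ and has its minimum on $[x,y]$. At that point, put $l_1=|x-w|$ and $l_2=|w-y|$. The leading amplitude and the Hessian determinant there are, respectively,

$$-8i\,e_d\,\chi'(w_d)\,(l_1l_2)^{(1-d)/2},\qquad e_d^2\,(1/l_1+1/l_2)^{d-1}.$$

By (3.12), the part of the next amplitude that depends on $V$ and $\eta$ equals, at that point, the leading amplitude times $X(x,y)/(2i)$. Apply stationary phase in $w'$ [23, Theorem 7.7.5], which is uniform for $\operatorname{Im}z\ge0$, and use $\int\chi'\,dw_d=1$. This yields (3.11).

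The number of derivatives of $\varphi$, $V$, and $\eta$ used above depends only on $d$, and we take $r_0$ to be at least that number. The cutoffs, the margin $\delta$, and the reflected-ray coordinates involve only the geometry. They persist under $C^{r_0}$-small changes of $\varphi$. This gives the stated uniformity. ∎

If $\Omega=\tilde\Omega$, then $X-\tilde X$ does not depend on $\Gamma$.

**Proposition 3.7** *Let two distinct triples be represented in $\mathcal K$. After interchanging them if necessary, one of the following holds.*

(I) *$\Omega$ has an oblique chord $[x_0,y_0]$ with $x_0\notin\partial\tilde\Omega$.*

(II) *$\Omega=\tilde\Omega$, and there is an oblique chord with $X(x_0,y_0)\ne\tilde X(x_0,y_0)$.*

PROOF: By Sard's theorem, almost every line is transversal to both boundaries. The normal lines form a family of dimension $d-1$ in a space of dimension $2d-2$, so they have measure zero. Hence almost every line meets each domain in finitely many oblique chords.

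Along such a line, the indicator function of a domain jumps exactly at the boundary points. So equal boundaries imply equal domains. If $\Omega\ne\tilde\Omega$, we may therefore assume that the relatively open set $\partial\Omega\setminus\partial\tilde\Omega$ is nonempty. The lines meeting it have positive measure, and (I) follows.

Suppose that $\Omega=\tilde\Omega$ and that (II) fails. Consider the finite measure

$$(V-\tilde V)1_\Omega\,dx+2(\beta-\tilde\beta)\,dS.$$

For almost every direction $e$, the set $\{e\cdot\nu=0\}$ has zero surface measure. By the area formula, the projection of our measure onto $e^\perp$ then has a density. This density is the sum of $X-\tilde X$ over the chords on the corresponding line, and so it vanishes almost everywhere.

The Fourier transform of the measure thus vanishes on $e^\perp$ for almost every $e$, and by continuity it vanishes identically. Hence $V=\tilde V$ in $\Omega$ and $\beta=\tilde\beta$ on $\partial\Omega$, a contradiction. ∎

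## 4. PROOFS OF THE MAIN THEOREMS

Given $d$ and $r$, set

$$N:=21d+7r+10,\qquad m:=\max\{r_0+1,\ 3dN+1\}.\tag{4.1}$$

We first divide the pairs of distinct triples into countably many families, each served by one chord.

Call a compact set $K\subset\mathcal K\times\mathcal K$ *admissible* if there are Euclidean coordinates, boxes $U_i=\{|x'|<\delta_0\}\times I_i$ with bounded intervals $I_1,I_2$ at positive distance, cutoffs $\zeta_i\in C_c^\infty(I_i)$, and unit vectors $v_i\in\mathbf R^{d-1}$, such that the following hold uniformly for $P=(p,\tilde p)\in K$.

(a) The set $\partial\Omega\cap U_i$ is a graph $x_d=h_i(x')$ on which $\zeta_i(x_d)=1$. The functions $h_i$ are bounded in $C^2$, and $|v_i\cdot\nabla h_i(0)|\ge c$.

(b) The expansion (3.11) holds for $p$.

(c) One of two alternatives holds throughout $K$. In case (I), $\partial\tilde\Omega\cap U_1=\emptyset$. In case (II), $\tilde\Omega=\Omega$, the expansion (3.11) holds for $\tilde p$ with the same $Y$, and $|X-\tilde X|\ge c$ for $x\in\partial\Omega\cap U_1$ and $y\in\partial\Omega\cap U_2$.

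By Proposition 3.6 and continuity, a pair satisfying (I) of Proposition 3.7 has an admissible neighborhood in $\mathcal K\times\mathcal K$. A pair satisfying (II) can be represented with $\varphi=\tilde\varphi$, and it then has an admissible neighborhood in the subspace $\{\varphi=\tilde\varphi\}$.

Apply the Lindelöf property in these two spaces for each $M$. We obtain a countable family of admissible sets that contains a representative, in one order or the other, of every pair of distinct triples represented in $\bigcup_M\mathcal K(m,M)$. This family does not depend on $\Gamma$.

For an admissible $K$ and $i_1,i_2\ge0$, define

$$\mathcal B(K,i_1,i_2):=\{\Gamma\in C_b^r:\ \text{(iii) of Theorem 2.1 holds with }i_1,i_2\text{ for some }P\in K\}.$$

This set is closed, by Proposition 3.1 and the compactness of $K$.

For a large integer $n$, put

$$k=n^6,\qquad\sigma=n^5,\qquad\rho=n^{-7},\qquad\varepsilon=n^{-N}.$$

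Fix a nonnegative $\theta\in C_c^\infty(\mathbf R^{d-1})$ with integral $1$. For $1\le a,b\le n$, let

$$f_a(x)=\rho^{1-d}\,\theta\Big(\frac{x'-an^{-4}v_1}\rho\Big)\zeta_1(x_d),\qquad g_b(x)=\rho^{1-d}\,\theta\Big(\frac{x'-bn^{-2}v_2}\rho\Big)\zeta_2(x_d).$$

Our random perturbation is

$$\gamma_n(s,t):=\varepsilon\sum_{a=1}^ns_af_a+\varepsilon\sum_{b=1}^nt_bg_b,$$

where the $s_a$ and $t_b$ are independent and uniformly distributed on $[-1,1]$. The bumps have disjoint supports, so

$$\|\gamma_n\|_\infty\le C\varepsilon n^{7(d-1)},\qquad\|\gamma_n\|_{C^{r+1}}\le Cn^{-2}.\tag{4.2}$$

**Proposition 4.1** *Let $K\subset\mathcal K(m,M)\times\mathcal K(m,M)$ be admissible, and let $i_1,i_2\ge0$ and $M_1>0$. There is $n_0$ such that*

$$\operatorname{Prob}\{\Gamma_0+\gamma_n\in\mathcal B(K,i_1,i_2)\}\le e^{-n}$$

*for all $n\ge n_0$ and all $\Gamma_0\in C_b^r$ whose $C^{r_0}$ norm on $|x|\le M+1$ is at most $M_1$.*

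PROOF: We use Section 3 with $\Gamma=\Gamma_0$. All estimates below are uniform in $P\in K$ and in $\Gamma_0$.

Put $j=4$ in case (I) and $j=5$ in case (II). Let $I\subset(0,\infty)$ be a compact interval containing all distances between points of $U_1$ and points of $U_2$. For $\ell\in I$, define

$$T_P(\ell;\gamma):=\frac1\sigma\int_{k/2+i}^{3k/2+i}z^j\big[Z(z;\gamma)-\tilde Z(z;\gamma)\big]\exp\Big(-\frac{(z-k)^2}{\sigma^2}-2i\ell z\Big)dz.\tag{4.3}$$

By Proposition 3.3, $T_P$ is holomorphic in $\gamma$ and bounded by $Ck^5$ for $\|\gamma\|_\infty<c_0$.

We will move the contour to $\operatorname{Im}z=\pm(\log k)^2$. On the vertical sides the exponential in (4.3) is $O(e^{-n^2/5})$, so their contribution is negligible.

*Step 1. Coinciding spectra make $T_P$ small.* Suppose that $P$ satisfies (iii) for $\Gamma_0+\gamma_n$. Then $Z-\tilde Z$ is a sum of $i_1+i_2$ terms $\pm(\lambda_i-z^2)^{-d-1}$, with uniformly bounded eigenvalues of the two problems. We may move the contour down to $\operatorname{Im}z=-(\log k)^2$ without meeting a pole. This gives

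$$\sup_{\ell\in I}|T_P(\ell;\gamma_n)|\le Ce^{-c(\log k)^2}.\tag{4.4}$$

*Step 2. The mixed derivatives of $T_P$.* Let $x_a\in U_1$ and $y_b\in U_2$ be the points of $\partial\Omega$ above $an^{-4}v_1$ and $bn^{-2}v_2$, respectively. Put $L_{ab}=|x_a-y_b|$.

Consider the distance between the points of the two graphs above $\xi_1v_1$ and $\xi_2v_2$. Its partial derivatives at $\xi_1=\xi_2=0$ are $-v_1\cdot\nabla h_1(0)$ and $v_2\cdot\nabla h_2(0)$. By (a), they stay bounded and bounded away from zero for $|\xi_1|,|\xi_2|\le1/n$.

Changing only $a$ therefore changes $L_{ab}$ by at least $cn^{-4}$. Changing $b$, with or without $a$, changes it by at least $cn^{-2}-Cn^{-3}$. Thus

$$cn^{-4}\le|L_{ab}-L_{a'b'}|\le C/n,\qquad(a,b)\ne(a',b').\tag{4.5}$$

In case (I), $f_a$ vanishes on $\partial\tilde\Omega$, so $D^2\tilde Z(z;0)(f_a,g_b)=0$. In case (II), the leading terms and the terms containing $Y$ cancel in $G^2-\tilde G^2$.

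Insert (3.11) into (3.9), use $\partial_\lambda=(2z)^{-1}\partial_z$, and estimate the derivatives of the remainders by Cauchy's formula on unit disks. On the contour at height $\operatorname{Im}z=(\log k)^2$, we obtain in both cases

$$z^jD^2(Z-\tilde Z)(z;0)(f_a,g_b)=\iint f_a(x)g_b(y)\,e^{2iz|x-y|}\big[c_*W(x,y)+O(1/k)\big]\,dS_x\,dS_y.$$

Here $c_*\neq0$ is a constant, $W=|x-y|^2$ in case (I), and $W=|x-y|^2(X-\tilde X)$ in case (II). In both cases $W$ is real, has constant sign, and satisfies $c\le|W|\le C$. The integrals of $f_a$ and $g_b$ over $\partial\Omega$ lie between $1$ and $C$.

Take $\ell=L_{a'b'}$ and put $\xi=|x-y|-\ell$. On the supports we have $|\xi|\le C/n$, so $e^{2iz\xi}$ is bounded on the raised contour. Differentiate (4.3) twice at $\gamma=0$, raise the contour, and evaluate the Gaussian integral. The result is

$$D^2T_P(\ell;0)(f_a,g_b)=c_*\sqrt\pi\iint f_a\,g_b\,W\,e^{2ik\xi-\sigma^2\xi^2}\,dS_x\,dS_y+O(1/k).$$

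If $(a',b')=(a,b)$, then $|\xi|\le C\rho$, and the exponential is $1+O(1/n)$. Otherwise $\sigma|\xi|\ge cn$ by (4.5). Therefore

$$\big|D^2T_P(L_{a'b'};0)(f_a,g_b)\big|\ \begin{cases}\ge c,&(a',b')=(a,b),\\ \le Cn^{-6},&(a',b')\ne(a,b).\end{cases}\tag{4.6}$$

*Step 3. One pair.* For a fixed $P\in K$, let

$$A_P:=\Big\{(s,t):\ \sup_{\ell\in I}|T_P(\ell;\gamma_n(s,t))|\le\varepsilon^2/n\Big\}.$$

Let $(s',t')$ be an independent copy of $(s,t)$. Two applications of the Cauchy–Schwarz inequality give the decoupling inequality

$$\operatorname{Prob}(A_P)^4\le\operatorname{Prob}\{(s,t),(s',t),(s,t'),(s',t')\in A_P\}.\tag{4.7}$$

Suppose that these four points lie in $A_P$. Add the four values of $T_P$ with the signs $+,-,-,+$, and expand at $\gamma=0$. The constant and linear terms cancel, and so do the quadratic terms involving only one group of bumps. By Cauchy's estimates, (4.1), and (4.2), the cubic remainder is at most

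$$Ck^5\varepsilon^3n^{21(d-1)}\le C\varepsilon^2/n.$$

Consequently,

$$\Big|\sum_{a,b}(s_a-s_a')(t_b-t_b')\,D^2T_P(\ell;0)(f_a,g_b)\Big|\le C/n,\qquad\ell\in I.$$

Taking $\ell=L_{ab}$ and using (4.6), we find $|s_a-s_a'|\,|t_b-t_b'|\le C/n$ for all $a$ and $b$. Hence either all the $|s_a-s_a'|$ or all the $|t_b-t_b'|$ are at most $(C/n)^{1/2}$. This event has probability at most $2(C/n)^{n/2}$, and (4.7) yields

$$\operatorname{Prob}(A_P)\le2(C/n)^{n/8}.\tag{4.8}$$

*Step 4. All pairs.* By (3.1) and (4.1), $K$ contains an $\varepsilon^3$-net with at most $e^{Cn}$ elements. Suppose that $\Gamma_0+\gamma_n(s,t)\in\mathcal B(K,i_1,i_2)$. Then (4.4) holds for some $P'\in K$. Let $P$ be a point of the net within $\varepsilon^3$ of $P'$.

The impedance $\Gamma_0+\gamma_n$ is bounded in $C^1$ by (4.2). The last assertion of Proposition 3.3, applied with this impedance, gives

$$\sup_{\ell\in I}|T_P(\ell;\gamma_n)|\le Ce^{-c(\log k)^2}+C\varepsilon^3k^6\le\varepsilon^2/n$$

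for large $n$. Thus $(s,t)\in A_P$. By (4.8), the probability that this happens for some $P$ in the net is at most $2e^{Cn}(C/n)^{n/8}$. This is less than $e^{-n}$ for large $n$. ∎

PROOF OF THEOREM 2.1: Let $\mathcal G$ be the complement of the union of the closed sets $\mathcal B(K,i_1,i_2)$, where $K$ runs through our countable family and $i_1,i_2\ge0$. If $\Gamma\in\mathcal G$, then no two distinct triples represented in $\bigcup_M\mathcal K(m,M)$ satisfy (iii). This is the asserted uniqueness.

Fix one of the sets $\mathcal B=\mathcal B(K,i_1,i_2)$. Smooth functions are dense in $C_b^r$. By (4.2) and Proposition 4.1, each smooth $\Gamma_0\in C_b^r$ is a limit of functions outside $\mathcal B$. So $\mathcal B$ is nowhere dense, and Baire's theorem shows that $\mathcal G$ is a dense $G_\delta$ set.

Now let $r\ge r_0$. Form the series $\gamma=\sum_n\gamma_n$ over all large $n$, with independent terms. By (4.2) it converges in $C_b^r$ uniformly in the coefficients, so its distribution has compact support.

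Fix any $\Gamma_*\in C_b^r$, and condition on all terms except the $n$th. The function $\Gamma_0=\Gamma_*+\gamma-\gamma_n$ is bounded in $C^{r_0}$, independently of $n$ and of the coefficients. Proposition 4.1 gives $\operatorname{Prob}\{\Gamma_*+\gamma\in\mathcal B\}\le e^{-n}$ for all large $n$, so this probability is zero. Hence each $\mathcal B$ is shy, and $\mathcal G$ is prevalent. ∎

PROOF OF THEOREM 2.2: Fix a function $\varphi$ representing $\Omega$. As before, countably many admissible sets cover the pairs of distinct triples in which both first components equal $\varphi$. We take these sets to consist of such pairs only.

Membership in $\mathcal B(K,i_1,i_2)$ then depends only on $\Gamma|_{\partial\Omega}$, and it defines a closed subset of $C^r(\partial\Omega)$. Every element of $C^r(\partial\Omega)$ extends to an element of $C_b^r$. The preceding proof therefore applies, with each $\gamma_n$ restricted to $\partial\Omega$. ∎

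PROOF OF THEOREM 2.3: Using Gevrey cutoffs, we can represent any Gevrey triple, for some $M$, by an element of $\mathcal K(r_0+1,M)$ whose components satisfy

$$|\partial^\alpha u|\le M^{|\alpha|+1}(\alpha!)^M\quad\text{for all }\alpha.$$

These elements form a compact set that is bounded in every $C^m$. The pairs of distinct Gevrey triples are thus covered by countably many admissible sets $K$, each bounded in every $C^m$.

For such a $K$, Proposition 4.1 applies for every $r$, after $M$ is enlarged. Hence any $\Gamma_0\in C_b^\infty$ can be moved out of $\mathcal B(K,i_1,i_2)$ by a compactly supported smooth perturbation that is arbitrarily small in any prescribed $C^r$ norm. Each $\mathcal B(K,i_1,i_2)\cap C_b^\infty$ is therefore closed and nowhere dense in $C_b^\infty$. Baire's theorem completes the proof. ∎

## 5. RECOVERY FROM FINITELY MANY EIGENVALUES

Under an a priori bound on the unknowns, fitting finitely many inexact eigenvalues is a convergent procedure.

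Let $\Gamma\in\mathcal G$, and let the true triple be represented by $p\in\mathcal K(m,M)$. Suppose that for each $n$ we know numbers $\mu_{n1},\dots,\mu_{nn}$ with $|\mu_{ni}-\lambda_i(p,\Gamma)|\le\delta_n$, where $\delta_n\to0$. Choose $p_n\in\mathcal K(m,M)$ to minimize

$$\max_{i\le n}|\lambda_i(p_n,\Gamma)-\mu_{ni}|.$$

**Proposition 5.1** *Minimizers exist. Every subsequence of $\{p_n\}$ has a further subsequence that converges in $C^{m-1}$ to a representative of the true triple.*

PROOF: Minimizers and convergent subsequences exist by compactness and Proposition 3.1. Comparison with $p$ gives $|\lambda_i(p_n,\Gamma)-\lambda_i(p,\Gamma)|\le2\delta_n$ for $i\le n$. So every limit point has the same spectrum as $p$. The proof of Theorem 2.1 gave uniqueness among all triples represented in $\mathcal K(m,M)$, and the assertion follows. ∎

This argument gives no rate of convergence.

## 6. EXAMPLES

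**Example 6.1** The theorems fail for $d=1$, whatever $\Gamma$ is. Take $\Omega=(0,1)$ and a potential $V$ that is not symmetric about $1/2$. Put $\tilde V(x)=V(1-x)$, and choose the two values of $\tilde\beta$ so that $\Gamma+\tilde\beta$ is the mirror image of $\Gamma+\beta$. The two spectra coincide. Our proof breaks down because a boundary consisting of two points has no room for many independent bumps.

**Example 6.2** Let $\Omega$ be a ball and let $\Gamma$ be of class $C^m$. The choice $\beta=-\Gamma|_{\partial\Omega}$ gives the Neumann condition, for which all rotations of a nonradial potential are isospectral. So Theorems 2.1 and 2.2 cannot hold with $m\le r$. We do not claim that the value of $m$ in (4.1) is close to optimal.

**Example 6.3** On a ball with $\beta=0$, the rotations of a potential have the same spectrum for every constant impedance. Thus even infinitely many spectra may fail to determine $V$. By Theorem 2.2, an arbitrarily $C^r$-small change of one constant impedance separates all $C^m$ potentials at once.

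**Example 6.4** Take $V=0$ and $\beta=0$, so that (1.1) describes a membrane with an elastically supported rim. By Theorem 2.1, there are positive functions $\Gamma$, arbitrarily close to $1$ in $C_b^r$, for which the eigenvalues determine both the shape and the position of every bounded smooth domain. Kac's question for smooth domains with a constant boundary condition is not settled by this.
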